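\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\usepackage[left=1in,right=1in,top=1in,bottom=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Hn}{\mathcal H_n(S)}
\newcommand{\T}{\mathcal T(S)}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbf P}
\newcommand{\II}{\mathbf I}
\newcommand{\Mod}{\mathrm{Mod}(S)}
\newcommand{\bG}{\partial\Gamma}

\begin{document}

\title{The Simple Root Pressure Metric far from the Fuchsian Locus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give the Hitchin component $\Hn$ the sum of its simple root pressure forms. For $n=3$ this is twice the Liouville pressure metric. We prove, for every $n\geq3$, that generic rays of $n$-differentials in the Hitchin parametrization move infinitely far from the Fuchsian locus. The moduli space of Hitchin representations therefore has infinite diameter, and Brock's equivariant quasi-isometry with the pants graph does not extend to higher rank. We also show that a divergent Cauchy sequence must pinch a closed curve.

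The main tool is an analogue of the ending lamination, whose leaves are allowed to cross. We show that it is unchanged when a sequence of representations is moved by a bounded distance. This rests on a Wolpert-type gradient estimate that is uniform over all closed curves, simple or not, and on a closing lemma for the cross ratio currents.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $S$ be a closed oriented surface of genus at least $2$. The global Weil--Petersson geometry of its Teichm\"uller space $\T$ is controlled by short curves. A divergent Cauchy sequence pinches a simple closed curve (Wolpert \cite{Wol75}, Masur \cite{Mas}). The gradient of a length function is bounded in terms of the length alone (Wolpert \cite{Wol08}). The moduli space has finite diameter, and $\T$ is equivariantly quasi-isometric to the pants graph (Brock \cite{Brock}).

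The Hitchin component $\Hn$ of representations of $\Gamma=\pi_1(S)$ into $\mathrm{PSL}(n,\R)$ contains $\T$ as its Fuchsian locus \cite{Hit}. Bridgeman, Canary, Labourie and Sambarino \cite{BCLS1} extended the Weil--Petersson metric to a pressure metric on $\Hn$, built from the spectral radius. Labourie and Wentworth \cite{LW} computed it at Fuchsian points. Dai \cite{Dai} showed that for $n=3$ the Hitchin parametrization gives geodesic coordinates at these points, and asked how far the resemblance with Weil--Petersson geometry goes. At large scale the resemblance is limited: in genus at least $3$, Blayac, Hamenst\"adt, Marty and Monti \cite{BHMM} found subsets of $\T$ of infinite Weil--Petersson diameter and finite pressure diameter.

A second family of pressure forms $\PP_1,\dots,\PP_{n-1}$ was introduced in \cite{BCLS2}. The form $\PP_k$ is built from the simple root length
\[
\alpha_k^\rho(\gamma)=\log\frac{\lambda_k(\rho(\gamma))}{\lambda_{k+1}(\rho(\gamma))},
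\]
where $\lambda_1>\dots>\lambda_n$ are the moduli of the eigenvalues. These lengths have entropy $1$ on all of $\Hn$ \cite{PS}, as hyperbolic length does on $\T$. The form $\PP_1$ is the \emph{Liouville pressure metric}. It plays the role of the Weil--Petersson metric in the conjectural picture described by Canary \cite{Can}, and Dai proposes it as the next case to study. We consider
\[
\PP=\PP_1+\dots+\PP_{n-1},
\]
which we call the \emph{simple root pressure metric}, and we write $d$ for its distance. It is a Riemannian metric, invariant under the mapping class group $\Mod$, and it restricts to a multiple of the Weil--Petersson metric on $\T$. Since $\PP_k=\PP_{n-k}$, we have $\PP=2\PP_1$ when $n=3$.

We follow the coordinate rays of the Hitchin parametrization out to infinity. Fix a Riemann surface $X$ homeomorphic to $S$ and a nonzero $q\in H^0(X,K^n)$. A \emph{real trajectory} of $q$ is a geodesic of the flat metric $|q|^{2/n}$ that avoids the zeros and on whose tangent vectors $q$ is real. For all but countably many $\theta$, the differential $e^{i\theta}q$ has no closed real trajectory.

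\begin{thm}\label{thm main}
Let $n\geq3$. Suppose that $q$ has no closed real trajectory, and let $\rho_t\in\Hn$ have Hitchin coordinates $(0,\dots,0,tq)$. Then
\[
\lim_{t\to\infty}d\big(\rho_t,\T\big)=\infty .
\]
\end{thm}

The distance to $\T$ is invariant under $\Mod$. This gives the following corollary, which for $n=3$ concerns the Liouville pressure metric on the space of convex projective structures.

\begin{cor}\label{cor Brock}
For $n\geq3$ the moduli space $\Hn/\Mod$ has infinite diameter. Consequently $(\Hn,d)$ is not equivariantly quasi-isometric to the pants graph, or to any metric space on which $\Mod$ acts isometrically with bounded quotient.
\end{cor}

Theorem \ref{thm main} comes from a general coarse invariant. Let $\G$ be the space of oriented geodesics in the universal cover of $S$. Each $\rho\in\Hn$ has a geodesic current $\omega^\rho$, which is the sum of its $n-1$ cross ratio currents (Section \ref{sec currents}). Call $g\in\G$ \emph{irrational} if it is an accumulation point of its own $\Gamma$-orbit, that is, if it is recurrent and not closed. The \emph{ending set} of a sequence $(\rho_m)$ is
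\[
\E(\rho_m)=\{g\in\G\text{ irrational}:\ \omega^{\rho_m}(U)\to\infty\text{ for every neighborhood $U$ of $g$}\}.
\]

\begin{thm}\label{thm ending}
Let $n\geq2$ and let $(\rho_m)$, $(\eta_m)$ be sequences in $\Hn$.
\begin{enumerate}[(i)]
\item If $\sup_m d(\rho_m,\eta_m)<\infty$, then $\E(\rho_m)=\E(\eta_m)$.
\item If $\E(\rho_m)$ is nonempty, then $d(\rho_1,\rho_m)\to\infty$.
\item If $\E(\rho_m)$ contains two crossing geodesics, then $d(\rho_m,\T)\to\infty$.
\end{enumerate}
\end{thm}

For example, suppose that $\omega^{\rho_m}/c_m$ converges to a current $\mu$, where $c_m\to\infty$. By Poincar\'e recurrence, the non-atomic part of $\mu$ is carried by $\E(\rho_m)$. So bounded subsets of $\Hn$ accumulate only at purely atomic currents. If the non-atomic part of $\mu$ has self-intersections, the sequence diverges from $\T$.

The same methods extend the theorem of Wolpert and Masur. Define the \emph{root length} of $\gamma\neq1$ by
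\[
\ell_\rho(\gamma)=\min_{1\le k\le n-1}\alpha_k^\rho(\gamma),
\]
and put $\ell_\rho(1)=0$.

\begin{thm}\label{thm complete}
Let $n\geq 2$. If a Cauchy sequence $(\rho_m)$ in $(\Hn,d)$ has no limit, then $\ell_{\rho_m}(\gamma)\to0$ for some $\gamma\neq1$ in $\Gamma$.
\end{thm}

We do not claim that $\gamma$ is simple. Curves of small root length may have many self-intersections, and this is the source of the difference with Teichm\"uller space. The proofs have the following ingredients.

\begin{itemize}
\item We write each $\PP_k$ as the Hessian of a relative entropy of explicit conditional measures on the circle at infinity. The normalizing volumes are bounded, by a symmetry of the pairing between currents and lengths.

\item We restrict the relative entropy to geodesics that follow a closed curve $\gamma$. The conditional measures then become ratios of exponential sums in the eigenvalues of $\rho(\gamma)$. From these we extract a bound for the gradient of $\ell_\rho(\gamma)$ that does not depend on the topology of $\gamma$.

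\item We show that every box of geodesics of mass at least $1$ returns to itself under an element of bounded root length. Conversely, curves of bounded root length that approach an irrational geodesic force the mass near it to blow up. Together with the gradient estimate, this proves Theorem \ref{thm ending}.

\item Along a ray of $n$-differentials, the asymptotics of Collier and Li \cite{CL} place trajectories of $n$ different directions in the ending set. Two of these cross as soon as $n\geq3$.
\end{itemize}

The third step is modeled on Kobayashi's proof that the curve complex is unbounded \cite{Kob}, and the ending set on the Weil--Petersson ending laminations of Brock, Masur and Minsky \cite{BMM}. For $n=3$, the limiting lengths along rays were found by Loftin, Tamburelli and Wolf \cite{LTW}, and the limiting currents by Reid \cite{Reid}. Reid's description in terms of real trajectories suggested the last step. We do not use those two results.

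For $n\geq4$ our argument uses all the simple roots, because we cannot prescribe which root is short in the closing lemma. We leave the following open.

\begin{conj}
For $n\geq4$, Theorem \ref{thm main} holds for the Liouville pressure metric $\PP_1$ alone.
\end{conj}

\paragraph{Structure of the article:} Section 2 sets up the pressure forms, the currents and the Hitchin rays. Section 3 contains the volume bound and the relative entropy formula. We prove the gradient estimate in Section 4 and the closing lemma in Section 5. Theorems \ref{thm ending} and \ref{thm complete} are deduced in Section 6, and Theorem \ref{thm main} in Section 7.

\section{Background and notation}

Give $X$ its hyperbolic metric. We write $UX$ for its unit tangent bundle, $\D$ for its universal cover and $\bG=\partial\D$. Then $\G$ is the set of pairs $(y,x)$ of distinct points of $\bG$, the geodesic running from $y$ to $x$. A \emph{box} is a product $J\times I\subset\G$ of two disjoint closed arcs. An element $\gamma\neq1$ has axis $(\gamma^-,\gamma^+)$, and is \emph{primitive} if it is not a proper power. A \emph{current} is a $\Gamma$-invariant Radon measure $\omega$ on $\G$. It defines a measure $\omega\otimes ds$ on $UX$, invariant under the geodesic flow, and we put $\langle\omega,f\rangle=\int_{UX}f\,d(\omega\otimes ds)$.

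\subsection{Reparametrization functions and pressure forms}\label{sec forms}

We lift each $\rho\in\Hn$ to $\mathrm{SL}(n,\R)$. By Labourie \cite{Lab06}, for $\gamma\neq1$ the eigenvalues of $\rho(\gamma)$ are real, of one sign, and distinct. Only finitely many conjugacy classes have $\ell_\rho$ below a given bound. There is a H\"older equivariant map $\xi=(\xi^1,\dots,\xi^{n-1})$ from $\bG$ to the space of flags. It sends distinct points to transverse flags and sends $\gamma^+$ to the attracting flag of $\rho(\gamma)$. For fixed $x$, the flag $\xi(x)$ depends analytically on the representation \cite{BCLS1}. Note that $\ell_\rho(\gamma^j)=|j|\,\ell_\rho(\gamma)$ for $j\in\mathbb Z$.

Choose a smooth $\rho$-equivariant family $\|\cdot\|_p$, $p\in\D$, of Euclidean norms of determinant one on $\R^n$. Let $w_k(x)\in\Lambda^k\R^n$ represent $\xi^k(x)$, and put
\[
B_k(p,x)=\log\|w_k(x)\|_p .
\]
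For a unit vector $v$ based at $p$ and pointing to $x$, let $\varphi_k(v)=-d_pB_k(p,x)(v)$. This H\"older function on $UX$ has periods $\log(\lambda_1\cdots\lambda_k)$. With $\varphi_0=\varphi_n=0$, the function
\[
f_k^\rho=2\varphi_k-\varphi_{k-1}-\varphi_{k+1}
\]
has periods $\alpha_k^\rho$. The pressure of $-f_k^\rho$ is zero \cite{PS}. If $m$ is its equilibrium state, the \emph{pressure intersection} is
\[
\II_k(\rho,\eta)=\int f_k^\eta\,dm\Big/\int f_k^\rho\,dm .
\]
We use the following facts from \cite{BCLS1,BCLS2}. The function $\II_k$ is analytic, is at least $1$, and equals $1$ on the diagonal. The form $\PP_k$ is by definition the Hessian of $\II_k(\rho,\cdot)$ at $\rho$, and $\PP_1$ is positive definite. Reversing the flow exchanges $\alpha_k$ and $\alpha_{n-k}$, so $\PP_k=\PP_{n-k}$.

\subsection{Positivity and cross ratio currents}\label{sec currents}

The map $\xi$ is positive in the sense of Fock and Goncharov \cite{FG}. We use this in the following form. Take distinct $z,x_0\in\bG$, and order $\bG\setminus\{z\}$ by either orientation. There is a basis $e_i\in\xi^i(x_0)\cap\xi^{n+1-i}(z)$ with the following property. Write $\xi(x)=u(x)\xi(x_0)$ with $u(x)$ lower triangular and unipotent. Then for $x<x'$ the matrix $u(x)^{-1}u(x')$ is totally nonnegative, with positive entries just below the diagonal. The $e_i$ may be rescaled by positive constants, and we take their determinant to be $\pm1$. We call this a \emph{chart with pole $z$ and origin $x_0$}.

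In a chart, let $v_l(x)$ be the $l$-th column of $u(x)$ and let $t_l(x)=u(x)_{l+1,l}$. The functions $t_l$ are continuous and strictly increasing. If $u$ is any totally nonnegative lower unipotent matrix, its $2\times2$ minors give
\begin{equation}\label{eq entries}
0\leq u_{ij}\leq u_{j+1,j}\,u_{j+2,j+1}\cdots u_{i,i-1}\qquad(i>j).
\end{equation}
Applying this to $u(x)^{-1}u(x')$ for nearby $x,x'$, we obtain the Stieltjes equations
\[
dv_l=v_{l+1}\,dt_l\quad(l<n),\qquad dv_n=0 .
\]

Choose one chart for $x$ and another for $y$, and define
\[
\Delta_k(y,x)=\det\big(v_1(x),\dots,v_k(x),v_1(y),\dots,v_{n-k}(y)\big),\qquad
K_k=\frac{|\Delta_{k-1}\Delta_{k+1}|}{\Delta_k^2}.
\]
We have $|\Delta_0|=|\Delta_n|=1$. For $1\le k\le n-1$, the function $\Delta_k$ vanishes exactly on the diagonal. Moreover $d_x\Delta_k=\Delta_k^x\,dt_k(x)$, where $\Delta_k^x$ is obtained by replacing $v_k(x)$ with $v_{k+1}(x)$. Similarly $d_y\Delta_k=\Delta_k^y\,dt_{n-k}(y)$. The three-term Pl\"ucker relation gives the classical Toda identity
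\begin{equation}\label{eq Toda}
d_xd_y\log|\Delta_k|=\pm K_k\,dt_k(x)\,dt_{n-k}(y).
\end{equation}
We define the positive measures
\[
\omega_k=K_k\,dt_{n-k}(y)\,dt_k(x),\qquad \omega^\rho=\omega_1+\dots+\omega_{n-1},\qquad \omega_0=\omega_n=0 .
\]
Let $y,y',x',x$ be in cyclic order for either orientation, and let $B=[y,y']\times[x',x]$. Integrating \eqref{eq Toda} gives
\begin{equation}\label{eq cr}
e^{-\omega_k(B)}=\left|\frac{\Delta_k(y',x')\,\Delta_k(y,x)}{\Delta_k(y,x')\,\Delta_k(y',x)}\right| .
\end{equation}
The sign of the exponent is determined because the right side is never $1$ and tends to $0$ as $y'\to x'$. In particular, the sign in \eqref{eq Toda} depends only on the orientations of the charts. Formula \eqref{eq cr} shows that $\omega_k$ is independent of the charts and is a current. These are the cross ratio currents of \cite{Lab07,MZ,BCLS2}. The flip $(y,x)\mapsto(x,y)$ exchanges $\omega_k$ and $\omega_{n-k}$, so it preserves $\omega^\rho$. Also, \eqref{eq cr} implies
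\begin{equation}\label{eq distortion}
\frac{K_k(y',x')\,K_k(y,x)}{K_k(y,x')\,K_k(y',x)}=\exp\big((2\omega_k-\omega_{k-1}-\omega_{k+1})(B)\big).
\end{equation}

If $\rho$ is Fuchsian, then $\omega_k=k(n-k)\mathcal L$, where $\mathcal L$ is the Liouville current of the hyperbolic structure. For $a,b,c,e$ in cyclic order it satisfies Bonahon's identity \cite{Bon}
\begin{equation}\label{eq Bonahon}
e^{-\mathcal L([a,b]\times[c,e])}+e^{-\mathcal L([b,c]\times[e,a])}=1 .
\end{equation}

Now fix $k$. The conditional measure of $\omega_k$ given $y$ is
\begin{equation}\label{eq cond}
\pi_y=K_k(y,\cdot)\,dt_k,\qquad
\pi_y([x,x'])=\left|\frac{\Delta_k^y}{\Delta_k}(y,x)-\frac{\Delta_k^y}{\Delta_k}(y,x')\right| .
\end{equation}
Up to a constant factor it is independent of the charts, and the second formula may be computed with any basis adapted to $\xi(y)$. In a chart with pole $y$, it is a multiple of $dt_k$. In the chart with pole $\gamma^-$ and origin $\gamma^+$, the matrix $\rho(\gamma)$ is diagonal. Hence
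\begin{equation}\label{eq scaling}
\pi_{\gamma^-}(\gamma A)=e^{-\alpha_k(\gamma)}\,\pi_{\gamma^-}(A).
\end{equation}

The next inequality is of the kind used for the collar lemmas of Lee and Zhang \cite{LZ} and of Beyrer and Pozzetti \cite{BP}.

\begin{lem}\label{lem collar}
If $y,z,z',x$ are in cyclic order, then
\[
\exp\big(-\omega_k([y,z]\times[z',x])\big)\leq1-\frac{\pi_y([z',x])}{\pi_y([z,x])}.
\]
\end{lem}

\begin{proof}
Use a chart with pole $y$ and origin $z$, ordered so that $z<z'<x$. Let $D(w)$ be the minor of $u(w)$ with the last $k$ rows and the first $k$ columns. By \eqref{eq cr} the left side is $D(z')/D(x)$. We have $D(z)=0$ and $dD=D'dt_k$, where $D'$ is another minor of $u$. By the Cauchy--Binet formula, $D'(w)$ is nondecreasing for $w\geq z$. So $D$ is a convex function of $t_k$, and $D(z')/D(x)\leq t_k(z')/t_k(x)$. This is the right side.
\end{proof}

\subsection{Rays in the Hitchin parametrization}

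Hitchin \cite{Hit} identifies $\Hn$ with $\bigoplus_{j=2}^nH^0(X,K^j)$. Conventions differ by a positive multiple of $q_n$, which does not affect Theorem \ref{thm main}. We use the convention of \cite{CL}, and we quote two results.

\begin{thm}[Collier--Li \cite{CL}, parallel transport asymptotics]\label{thm CL}
Let $\rho_t$ have coordinates $(0,\dots,0,tq)$, and let $z$ be a local coordinate with $q=dz^n$. The complex flat bundle of $\rho_t$ has a local frame, depending on $t$ and determined up to sign by $dz$, with the following property. Every point of the domain of $z$ has a neighborhood in which the parallel transport along a straight segment of length $L$ and direction $e^{i\theta}$ is
\[
\big(1+O(t^{-1/2n})\big)\,\operatorname{diag}\Big(\exp\big(-2Lt^{1/n}\cos(\theta+2\pi j/n)\big)\Big)_{j=0}^{n-1}
\qquad(t\to\infty).
\]
\end{thm}

\begin{thm}[Vorobets {\cite[Theorem 1.7]{Vor}}]\label{thm Vor}
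For almost every point of a compact translation surface, the directions of the nonsingular periodic geodesics through that point are dense in the circle.
\end{thm}

\section{Thermodynamic formalism for the simple roots}

\subsection{Equilibrium states}

For $p\in\D$, let $\mu_p^k$ be the arc length measure of the curve $\xi^k$ in $\mathbb P(\Lambda^k\R^n)$, for the norm at $p$. In a chart, taking $w_l=v_1\wedge\dots\wedge v_l$ and $B_0=B_n=0$, it is
\[
\mu_p^k=\exp(B_{k-1}+B_{k+1}-2B_k)\,dt_k .
\]
This family of measures is equivariant. If $p'$ lies on the ray from $p$ to $x$, then
\begin{equation}\label{eq conformal}
\frac{d\mu^k_{p'}}{d\mu^k_p}(x)=\exp\int_p^{p'}f_k .
\end{equation}
The current $\omega_k$ has a positive continuous density with respect to $\mu_p^{n-k}\otimes\mu_p^k$, and this density is equivariant in $(p,y,x)$. By cocompactness and \eqref{eq conformal}, the geodesics passing within distance $1$ of $p$ and then of $p'$ have mass comparable to $\exp(-\int_p^{p'}f_k)$. This is the Gibbs property. So $\omega_k\otimes ds$ is a multiple of the equilibrium state of $-f_k$ (see \cite{BR,Led}; the case $k=1$ is \cite[Theorem 1.3]{BCLS2}). In particular it is ergodic, and
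\[
\II_k(\rho,\eta)=\frac{\langle\omega_k^\rho,f_k^\eta\rangle}{V_k(\rho)},\qquad
V_k(\rho):=\langle\omega_k^\rho,f_k^\rho\rangle>0 .
\]

\subsection{The volumes are bounded}

The following lemma extends the symmetry of Bonahon's intersection form to lengths that depend on the orientation.

\begin{lem}\label{lem sym}
For $\rho,\eta\in\Hn$ and all $k,l$, we have $\langle\omega_k^\rho,\varphi_l^\eta\rangle=\langle\omega_l^\eta,\varphi_k^\rho\rangle$.
\end{lem}

\begin{proof}
Put $a_x=d_pB_k^\rho(\cdot,x)$ and $a'_x=d_pB_l^\eta(\cdot,x)$. These are equivariant families of closed $1$-forms on $\D$, continuous and of bounded variation in $x$. Let $\chi$ be a smooth compactly supported function on $\D$ with $\sum_{\gamma\in\Gamma}\chi\circ\gamma=1$. Define
\[
Q=\int_{\D}\chi\int_{x\in\bG}(d_xa_x)\wedge a'_x .
\]
Integration by parts on $\bG$ shows that $Q$ is symmetric in $a$ and $a'$. So it suffices to prove that $Q=\pm\langle\omega_k^\rho,\varphi_l^\eta\rangle$ with a universal sign.

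Use positively oriented charts for $\rho$, and write $d_xB_k=B^x\,dt_k$. Let $y(p,x)$ be the initial point of the geodesic through $p$ that ends at $x$. Put
\[
R_x(p)=B^x(p,x)-\frac{\Delta_k^x}{\Delta_k}\big(y(p,x),x\big).
\]
For fixed $y$, the measure $d_x\log(\|w_k(x)\|_p/|\Delta_k(y,x)|)$ does not depend on the charts. Hence neither does $R_x(p)\,dt_k(x)$. It follows that $A=\int R_x\,a'_x\,dt_k(x)$ is a continuous $\Gamma$-invariant $1$-form on $\D$. Therefore $\int_\D d\chi\wedge A=0$.

Fix $x$. The second term of $R_x$ is constant on the geodesics ending at $x$. By \eqref{eq Toda}, its differential is $\pm K_k\,dt_{n-k}(y)$. Stokes' formula for $\chi R_xa'_x$ gives
\[
\int_\D R_x\,d\chi\wedge a'_x+\int_\D\chi\,d_pB^x\wedge a'_x
=\pm\int\Big(\int_{(y,x)}\chi\,a'_x\Big)K_k(y,x)\,dt_{n-k}(y),
\]
with a universal sign. Now integrate against $dt_k(x)$. The left side becomes $0+Q$. The right side becomes $\mp\langle\omega_k^\rho,\varphi_l^\eta\rangle$.
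\end{proof}

\begin{prop}\label{prop vol}
The sum $V=V_1+\dots+V_{n-1}$ is constant on $\Hn$. In particular $V_k(\rho)\leq V$ for all $k$ and $\rho$.
\end{prop}

\begin{proof}
The Cartan matrix is symmetric. So by Lemma \ref{lem sym}, the sum $\sum_k\langle\omega_k^\rho,f_k^\eta\rangle$ is symmetric in $\rho$ and $\eta$. Therefore
\[
V(\rho)\leq\sum_kV_k(\rho)\II_k(\rho,\eta)=\sum_kV_k(\eta)\II_k(\eta,\rho)\leq V(\eta)\max_k\II_k(\eta,\rho).
\]
Each $\II_k-1$ vanishes to second order on the diagonal. Exchanging $\rho$ and $\eta$, we see that $\log V$ has zero differential everywhere.
\end{proof}

\subsection{A relative entropy formula}\label{sec entropy}

Fix $k$ and a simple closed geodesic $c$ on $X$. By a \emph{lift} we mean a lift $e$ of $c$ to $\D$ together with a transverse orientation. It divides $\bG$ into an open arc $I_e$ in front of it and an open arc $J_e$ behind it. A \emph{child} of $e$ is a lift $e'$ for which $I_{e'}$ is maximal among the arcs of lifts strictly contained in $I_e$.

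By ergodicity, for any $\eta\in\Hn$, almost every geodesic for $\omega_k^\eta$ crosses infinitely many lifts in the future. So for $y\in J_e$, the arcs of the children partition $I_e$ up to a $\pi_y^\eta$-null set. Write $\pi_y=\pi_y^\rho$, and define
\[
\kappa(y,e)=\sum_{e'\text{ child of }e}\pi_y(I_{e'})\,
\log\frac{\pi_y(I_{e'})/\pi_y(I_e)}{\pi_y^\eta(I_{e'})/\pi_y^\eta(I_e)}\ \geq0 .
\]

\begin{lem}\label{lem entropy}
Let $\mathcal F$ be a fundamental domain for $\Gamma$ in $\{(y,e):y\in J_e\}$. Then
\[
V_k(\rho)\big(\II_k(\rho,\eta)-1\big)=\int_{\mathcal F}\kappa(y,e)\,dt_{n-k}(y),
\]
where $t_{n-k}$ refers to $\rho$ and the integral includes the sum over $e$.
\end{lem}

\begin{proof}
The $\Gamma$-orbits of triples $(y,x,e)$ with $(y,x)\in J_e\times I_e$ form a cross-section $Y$ of the geodesic flow. The return map $T$ replaces $e$ by the child $e'$ with $x\in I_{e'}$. It preserves the finite measure induced by $\omega_k^\rho$. Let $p,p'$ be the points where $(y,x)$ crosses $e,e'$, and let $F=\int_p^{p'}f_k^\eta$. By Kac's formula, $F$ is integrable and $\int_YF\,d\omega_k^\rho=\langle\omega_k^\rho,f_k^\eta\rangle$.

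Using the continuous density of $\pi_y^\eta$ with respect to the measure $\mu_p^k$ of $\eta$, define a function on $Y$ by
\[
\psi(y,x,e)=\log\pi_y^\eta(I_e)-\log\frac{d\pi_y^\eta}{d\mu_p^k}(x).
\]
By \eqref{eq conformal},
\[
\psi\circ T-\psi=F-\log\frac{\pi_y^\eta(I_e)}{\pi_y^\eta(I_{e'})}\leq F .
\]
A measurable coboundary that is bounded above by an integrable function has integral zero, by the ergodic theorem and recurrence. Hence
\[
\langle\omega_k^\rho,f_k^\eta\rangle=\int_Y\log\frac{\pi_y^\eta(I_e)}{\pi_y^\eta(I_{e'})}\,d\omega_k^\rho .
\]
Subtract the same identity with $\eta=\rho$, and integrate over $x$.
\end{proof}

\section{Variation of root lengths}

The constant in the following estimate is independent of both the representation and the curve.

\begin{thm}\label{thm gradient}
For each $L>0$ there is $C=C(L,n,S)$ with the following property. Suppose that $\gamma$ is primitive and that $L\leq\ell_\rho(\gamma)\leq\alpha_k^\rho(\gamma)\leq2L$. Then the derivative $\dot\alpha$ of $\alpha_k(\gamma)$ in any direction $v\in T_\rho\Hn$ satisfies
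\[
\dot\alpha^2\leq C\,\PP_k(v,v).
\]
\end{thm}

\begin{proof}
Choose a simple closed geodesic $c$ that crosses the closed geodesic of $\gamma$ transversely. The axis of $\gamma$ crosses a sequence of lifts $e_i$, $i\in\mathbb Z$, each a child of the previous one. We have $\gamma e_i=e_{i+b}$ for some $b\geq1$. Let $x_0$ be the endpoint of $e_0$ on the left of the axis, and put
\[
x_j=\gamma^jx_0,\qquad A_j=[x_j,\gamma^+],\qquad F=(x_{-1},x_0).
\]
All these arcs are taken on the left of the axis. We write $dt=dt_{n-k}(y)$ and $r=e^{-\alpha_k(\gamma)}$.

\medskip\noindent\emph{Step 1. The pairs $(y,e_i)$ with $y\in F$ and $i\geq2b$ are inequivalent under $\Gamma$.}

This is a geometric form of the Fine--Wilf argument on periodic words. Suppose that $h(y,e_i)=(y',e_{i'})$ for two such pairs. The sequence of lifts crossed on the way from $y$ to $e_i$ ends with $e_0,\dots,e_i$, and similarly for $y'$. So $he_{i-j}=e_{i'-j}$ for $0\leq j\leq2b$. It follows that $h^{-1}\gamma h$ and $\gamma$ agree on $e_{i-j}$ for $b\leq j\leq2b$. An element stabilizing two distinct geodesics above $c$ is trivial, so $h$ commutes with $\gamma$. Since $\gamma$ is primitive, $h$ is a power of $\gamma$. Since $y$ and $hy$ both lie in $F$, we get $h=1$.

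\medskip\noindent\emph{Step 2. A lower bound for $\PP_k$.}

For $y\in F$, scale $\pi_y^\eta$ so that it gives $I_{e_{2b}}$ the same mass as $\pi_y$ does. Put $M_j=\pi_y(A_j)$ and $M_j^\eta=\pi_y^\eta(A_j)$.

By the chain rule, $\sum_{i=2b}^{N-1}\kappa(y,e_i)$ is the relative entropy of $\pi_y$ with respect to $\pi_y^\eta$ on a partition of $I_{e_{2b}}$. The cells of this partition are $I_{e_N}$ and the arcs of those children of $e_{2b},\dots,e_{N-1}$ that the axis does not cross. Relative entropy dominates the squared Hellinger distance. Letting $N\to\infty$, we get
\[
\sum_{i\geq2b}\kappa(y,e_i)\geq\sum_{W}\Big(\sqrt{\pi_y(W)}-\sqrt{\pi_y^\eta(W)}\Big)^2,
\]
where $W$ runs over the arcs of all such children of the $e_i$, $i\geq2b$. For $j\geq2$, the arc $A_j$ is a union of some of these arcs, up to a null set. By the triangle inequality in $\ell^2$, the right side is at least $\big(\sqrt{M_j}-\sqrt{M_j^\eta}\big)^2$.

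Now let $\eta=\rho_s$ be a smooth path with velocity $v$ at $\rho_0=\rho$, and denote derivatives at $s=0$ by a dot. We have $\II_k(\rho,\rho_s)-1=\frac12\PP_k(v,v)s^2+o(s^2)$. Lemma \ref{lem entropy}, Step 1, Proposition \ref{prop vol} and Fatou's lemma give
\begin{equation}\label{eq Fisher}
\int_F\ \sup_{j\geq2}\frac{\dot M_j^2}{M_j}\,dt\leq2V\,\PP_k(v,v).
\end{equation}

\medskip\noindent\emph{Step 3. Exponential sums.}

Let $y\in(\gamma^-,x_0)$ and $j\geq0$. By \eqref{eq cr},
\[
D_j:=\frac{\Delta_k(y,x_j)\,\Delta_k(\gamma^-,\gamma^+)}{\Delta_k(y,\gamma^+)\,\Delta_k(\gamma^-,x_j)}
=\exp\big(-\omega_k([\gamma^-,y]\times A_j)\big)\in(0,1).
\]
Put $N_j=M_jD_j$. Both $\Delta_k(y,x)$ and $\Delta_k^y(y,x)$ are linear forms in $w_k(x)$. The vector $w_k(x_j)$ is proportional to $\Lambda^k\rho(\gamma)^jw_k(x_0)$, which we expand in eigenvectors. After division by the largest one, the eigenvalues of $\Lambda^k\rho(\gamma)$ are $1$, $r$, and numbers $\theta_i$. Since every simple root of $\gamma$ is at least $L$, we have $0<\theta_i\leq re^{-L}$ and $r\leq e^{-L}$. Using \eqref{eq cond}, we find
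\begin{equation}\label{eq sums}
D_j=1+\beta r^j+\sum_i\beta_i\theta_i^j,\qquad N_j=\nu r^j+\sum_i\nu_i\theta_i^j .
\end{equation}
For $y\in F$ the same expansions hold for $\rho_s$, and all the coefficients and eigenvalues are smooth in $s$.

We need two estimates for the leading coefficient $\nu=\nu(y)$. By \eqref{eq distortion}, for $x\in A_j$ we have
\[
K_k(y,x)\leq D_j^{-2}\,\frac{K_k(y,\gamma^+)}{K_k(\gamma^-,\gamma^+)}\,K_k(\gamma^-,x),
\]
and the ratio of the two sides tends to $1$ uniformly on $A_j$ as $j\to\infty$. Integrate over $A_j$ and use \eqref{eq scaling}. The integral of the right side is $D_j^{-2}r^j$ times a positive number independent of $j$. Letting $j\to\infty$ identifies that number as $\nu$. Thus $\nu>0$ and
\begin{equation}\label{eq upper}
D_j^2M_j\leq\nu r^j .
\end{equation}

As $y$ moves from $\gamma^-$ to $x_0$, the function $D_0$ decreases from $1$ to $0$, and $-d\log D_0=M_0\,dt$. By \eqref{eq upper} we have $-D_0\,dD_0\leq\nu\,dt$. So $\nu\,dt$ gives the arc $(\gamma^-,x_0)$ mass at least $1/2$. On the other hand,
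\[
\int_{\gamma^{-i}F}\nu\,dt=\lim_{j\to\infty}r^{-j}\omega_k(\gamma^{-i}F\times A_j)=r^i\int_F\nu\,dt\qquad(i\geq0),
\]
by invariance of $\omega_k$. Summing over $i$ yields
\begin{equation}\label{eq lower}
\int_F\nu\,dt\geq\frac{1-r}{2}\geq\frac{1-e^{-L}}2 .
\end{equation}

\medskip\noindent\emph{Step 4. Extracting $\dot\alpha$.}

Fix $y\in F$ and put $u_j=D_j^2\dot M_j=\dot N_jD_j-N_j\dot D_j$. By \eqref{eq sums},
\[
u_j=(\dot\nu-j\nu\dot\alpha)\,r^j+\sum_{\theta\in\Theta}(a_\theta+jb_\theta)\,\theta^j .
\]
Here $\Theta$ is a set of at most $\binom nk^2$ numbers in $(0,re^{-L}]$. We have no control on $\dot\nu$, $a_\theta$ or $b_\theta$, so we eliminate them. Let $Z$ be the shift $u_j\mapsto u_{j+1}$. Apply $(Z-r)\prod_{\theta\in\Theta}(Z-\theta)^2$ and evaluate at $j=2$. This gives
\[
\nu|\dot\alpha|\,r^3\prod_{\theta\in\Theta}(r-\theta)^2\leq2^{2|\Theta|+1}\sup_{j\geq2}|u_j| .
\]
We have $r\geq e^{-2L}$ and $r-\theta\geq e^{-2L}(1-e^{-L})$. Also $u_j^2\leq\nu\,\dot M_j^2/M_j$, by \eqref{eq upper} and $D_j<1$. Therefore
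\[
\nu\,\dot\alpha^2\leq C(L,n)\,\sup_{j\geq2}\frac{\dot M_j^2}{M_j}.
\]
Integrating over $F$ and using \eqref{eq Fisher} and \eqref{eq lower} completes the proof.
\end{proof}

\begin{cor}\label{cor persist}
For each $L>0$ there is $\delta(L)>0$, depending also on $n$ and $S$, with the following property. If $\gamma$ is primitive, $\ell_\rho(\gamma)\leq L$ and $d(\rho,\eta)<\delta(L)$, then $\ell_\eta(\gamma)\leq2L$.
\end{cor}

\begin{proof}
Along a smooth path, $\ell(\gamma)$ is a minimum of finitely many smooth functions. At almost every time, its derivative is that of a root $\alpha_k(\gamma)$ attaining the minimum. By Theorem \ref{thm gradient}, a path along which $\ell(\gamma)$ crosses $[L,2L]$ has length at least $L/\sqrt C$.
\end{proof}

\section{A closing lemma}

\begin{prop}\label{prop closing}
There are $c,T_0>0$, depending only on $n$ and $S$, with the following property. Let $\rho\in\Hn$ and let $B$ be a box with $\omega^\rho(B)\geq1$. Then for all $T\geq T_0$,
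\[
\sum_{\substack{h\in\Gamma,\ hB\cap B\neq\emptyset\\ \ell_\rho(h)\leq T}}e^{-\ell_\rho(h)}\geq cT .
\]
\end{prop}

\begin{proof}
Let $\varepsilon\in(0,1/n)$ be a small constant, depending only on $n$. Shrink $B=J\times I$ until $\max_l\omega_l(B)=\varepsilon$, and let $k$ attain the maximum. Constants in this proof depend only on $n$, unless they involve $V$.

\medskip\noindent\emph{Step 1. The flags vary little over $B$.}

Let $(y_0,x_0)$ be a corner of $B$. On $I$ use a chart with pole $y_0$, origin $x_0$ and basis $e_1,\dots,e_n$, ordered so that $x_0$ is the first point of $I$. On $J$ use a chart with pole $x_0$ and origin $y_0$, ordered so that $y_0$ is the first point of $J$. Its basis can be taken to be $\pm e_n,\dots,\pm e_1$. Then $K_l(y_0,x)=K_l(y,x_0)=1$ for all $l$. By \eqref{eq distortion},
\[
e^{-2\varepsilon}\leq K_l\leq e^{2\varepsilon}\quad\text{on }B .
\]
Let $X_l$ be the $dt_l$-mass of $I$ and $Y_l$ the $dt_{n-l}$-mass of $J$. It follows that $X_lY_l\leq\varepsilon e^{2\varepsilon}$. Rescaling the $e_i$ multiplies $X_l$ by an arbitrary positive constant and divides $Y_l$ by the same constant. So we may assume that $X_l=Y_l=O(\sqrt\varepsilon)$ for every $l$.

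By \eqref{eq entries}, the unipotent matrices of both charts are $1+O(\sqrt\varepsilon)$ on $I$ and on $J$. Hence there is a continuous map $G:B\to\mathrm{GL}(n,\R)$, with $G=1+O(\sqrt\varepsilon)$ in the basis $(e_i)$, whose $i$-th column spans
\[
E_i(y,x)=\xi^i(x)\cap\xi^{n+1-i}(y).
\]

\medskip\noindent\emph{Step 2. Eigenvalues of a return.}

Suppose that $g$ and $hg$ both lie in $B$. Then $\rho(h)G(g)=G(hg)\,a$ for a diagonal matrix $a$. Put $\tau_h(g)=\log|a_k/a_{k+1}|$. The matrix $\rho(h)$ is conjugate to $aw$, where $w=G(g)^{-1}G(hg)$. For $\varepsilon$ small we have $\|w-1\|<1/2$.

If $z\in\mathbb C$ lies outside all the disks $\{|z-a_i|\leq|a_i|/2\}$, then $\|(a-z)^{-1}a\|<2$. So $a(1+s(w-1))-z$ is invertible for $0\leq s\leq1$. As in Gershgorin's theorem, each component of the union of the disks contains as many eigenvalues of $\rho(h)$ as entries of $a$. On a component, the modulus varies by a factor at most $3^n$. Considering the two eigenvalues that correspond to $a_k$ and $a_{k+1}$, we get
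\begin{equation}\label{eq tau}
\ell_\rho(h)\leq|\tau_h(g)|+A,\qquad A=2n\log3 .
\end{equation}

\medskip\noindent\emph{Step 3. The mass of a return.}

We claim that
\begin{equation}\label{eq overlap}
\omega_k(B\cap h^{-1}B)\leq Ce^{-\ell_\rho(h)} .
\end{equation}
Let $g=(y,x)\in B\cap h^{-1}B$, and write $\rho(h)u(x)=u(hx)\,b$ with $b$ upper triangular. From $dv_k=v_{k+1}dt_k$, the Jacobian of $h$ at $x$ for the measure $dt_k$ is $|b_{k+1}/b_{k}|$, where the $b_i$ are the diagonal entries. The matrix $u^{-1}G$ is upper triangular and close to $1$. So this Jacobian is comparable to $e^{-\tau_h(g)}$.

Consider the part of $B\cap h^{-1}B$ where $\tau_h\leq0$. There the Jacobian is at least $C^{-1}e^{\ell_\rho(h)}$, by \eqref{eq tau}. Since $hx\in I$, the points $x$ that occur have $dt_k$-mass at most $Ce^{-\ell_\rho(h)}X_k$. This part therefore has $\omega_k$-mass at most $Ce^{-\ell_\rho(h)}e^{2\varepsilon}X_kY_k$. The part where $\tau_h\geq0$ is carried by $h$ to the part of $B\cap hB$ where $\tau_{h^{-1}}\leq0$. Invariance of $\omega_k$ now gives \eqref{eq overlap}.

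\medskip\noindent\emph{Step 4. Recurrence.}

Let $\mathcal U$ be the principal $\R$-bundle over $\G$ of norms on the line $\operatorname{Hom}(E_{k+1},E_k)$. The quotient $\mathcal U/\Gamma$ is the $k$-th simple root flow of \cite{BCLS2}, whose periods are $\alpha_k$. Its volume for $\omega_k\otimes ds$ is $V_k(\rho)\leq V$. The map $G$ trivializes $\mathcal U$ over $B$. In this trivialization, $h$ shifts the $\R$-coordinate by $\tau_h$, up to sign.

Let $T\geq T_0:=2A$ and $Z=B\times[0,T-A]\subset\mathcal U$. Apply the Cauchy--Schwarz inequality to the multiplicity function of the projection $Z\to\mathcal U/\Gamma$. This gives
\[
\big(\varepsilon(T-A)\big)^2\leq V\sum_{h\in\Gamma}\operatorname{vol}(Z\cap h^{-1}Z).
\]
If the term of $h$ is nonzero, then $hB\cap B\neq\emptyset$, and $\ell_\rho(h)\leq T$ by \eqref{eq tau}. By \eqref{eq overlap}, that term is at most $C(T-A)e^{-\ell_\rho(h)}$. The proposition follows, with $c=\varepsilon^2/(2CV)$.
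\end{proof}

\section{Ending sets and Cauchy sequences}

\subsection{Irrational geodesics as limits of short curves}

We begin with a standard fact about the action of $\Gamma$ on the circle.

\begin{lem}\label{lem axes}
Suppose that $h_m\to\infty$ in $\Gamma$, and that $g_m\to g$ and $h_mg_m\to g$ in $\G$, where $g=(y,x)$. Then, after replacing some of the $h_m$ by their inverses, the axis of $h_m$ tends to $g$, and $h_m\to x$ locally uniformly on $\bG\setminus\{y\}$.
\end{lem}

\begin{proof}
Every subsequence has a further subsequence along which, for some $a,b\in\bG$, we have $h_m\to a$ locally uniformly on $\bG\setminus\{b\}$. The hypothesis forces each of $x$ and $y$ to equal $a$ or $b$. So $\{a,b\}=\{x,y\}$. In particular $a\neq b$, and then $h_m^+\to a$ and $h_m^-\to b$.
\end{proof}

The axes in a conjugacy class form a closed discrete subset of $\G$. So an irrational geodesic is not an axis, and it has trivial stabilizer. Fix $L_0\geq T_0$ with $cL_0>1$, where $c$ and $T_0$ are the constants of Proposition \ref{prop closing}.

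\begin{prop}\label{prop equiv}
Let $g$ be irrational and let $(\rho_m)$ be a sequence in $\Hn$. The following are equivalent.
\begin{enumerate}[(a)]
\item $g\in\E(\rho_m)$.
\item For large $m$ there are primitive $h_m$, with axes tending to $g$, such that $\ell_{\rho_m}(h_m)\leq L_0$.
\item For large $m$ there are $h_m\neq1$, with axes tending to $g$, such that $\ell_{\rho_m}(h_m)$ is bounded.
\end{enumerate}
\end{prop}

\begin{proof}
Assume (a). For large $m$ we can choose boxes $B_m$ shrinking to $g$ with $\omega^{\rho_m}(B_m)\geq1$. The identity contributes $1<cL_0$ to the sum in Proposition \ref{prop closing}. So there is $h_m\neq1$ with $h_mB_m\cap B_m\neq\emptyset$ and $\ell_{\rho_m}(h_m)\leq L_0$. An element occurring infinitely often would fix $g$, so $h_m\to\infty$. By Lemma \ref{lem axes} we may assume that the axes tend to $g$. Passing to primitive roots gives (b). Clearly (b) implies (c).

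Assume (c), with $\ell_{\rho_m}(h_m)\leq L$, and write $g=(y,x)$. Since $g$ is not an axis, $h_m\to\infty$. Hence $h_m\to x$ locally uniformly on $\bG\setminus\{y\}$. Let $J\times I$ be a box containing $g$ in its interior. Let $W$ be the closed arc between $J$ and $I$ on the left of $g$.

Choose $\gamma_i\to\infty$ in $\Gamma$ such that $\gamma_ig\to g$ and each $\gamma_ig$ lies in the interior of $J\times I$. The arcs $\gamma_i^{-1}W$ lie on the left of $g$. By Lemma \ref{lem axes}, they eventually lie in any neighborhood of $\{x,y\}$. So, given $N$, we can select $N$ of them that are pairwise disjoint. Renumber these as
\[
\gamma_i^{-1}W=[z_i,z_i'],\qquad z_i\in\gamma_i^{-1}J,\quad z_i'\in\gamma_i^{-1}I\qquad(1\leq i\leq N),
\]
in order from $y$ to $x$. For large $m$, the axis of $h=h_m$ lies in all the boxes $\gamma_i^{-1}(J\times I)$, and all $N$ arcs lie in $[z_1,hz_1]$.

Choose $k$ with $\alpha_k^{\rho_m}(h)\leq L$, and put $\zeta(z)=\pi_{h^-}([z,h^+])$, computed for $\rho_m$ and $k$. By \eqref{eq scaling}, the function $\zeta$ decreases by a factor at most $e^L$ over $[z_1,hz_1]$. So $\zeta(z_i')/\zeta(z_i)\geq e^{-L/N}$ for some $i$. The box $[h^-,z_i]\times[z_i',h^+]$ is contained in $\gamma_i^{-1}(J\times I)$. Lemma \ref{lem collar} and invariance give
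\[
\omega^{\rho_m}(J\times I)\geq-\log\big(1-e^{-L/N}\big)
\]
for all large $m$. Since $N$ is arbitrary, (a) holds.
\end{proof}

The point of Proposition \ref{prop equiv} is that any bound on the root lengths can be traded for the fixed bound $L_0$. This lets us apply Corollary \ref{cor persist} repeatedly with steps of a fixed size.

\begin{proof}[Proof of Theorem \ref{thm ending}]
(i) Suppose first that $d(\rho_m,\eta_m)<\delta(L_0)$ for all $m$. Let $g\in\E(\rho_m)$, and take $h_m$ as in Proposition \ref{prop equiv}(b). By Corollary \ref{cor persist} we have $\ell_{\eta_m}(h_m)\leq2L_0$. So $g\in\E(\eta_m)$, by the implication (c)$\Rightarrow$(a). By symmetry the two ending sets are equal. In general, join $\rho_m$ to $\eta_m$ by paths of bounded length. Cut each into the same number of pieces, all shorter than $\delta(L_0)$, and apply the first case to each piece.

(ii) Passing to a subsequence can only enlarge the ending set. A constant sequence has empty ending set. So by (i), no subsequence of $(\rho_m)$ is bounded.

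(iii) Otherwise some subsequence stays at bounded distance from a sequence of Fuchsian representations. By (i), the ending set of the latter contains two crossing geodesics $g,g'$. After possibly reversing $g'$, they lie in the interiors of boxes $[a,b]\times[c,e]$ and $[b,c]\times[e,a]$. The Liouville masses of both boxes then tend to infinity. This contradicts \eqref{eq Bonahon}.
\end{proof}

\subsection{Cauchy sequences}

\begin{proof}[Proof of Theorem \ref{thm complete}]
The sequence has no convergent subsequence. So the Hilbert length $\log(\lambda_1/\lambda_n)$ of some element $\beta$ is unbounded along it (see \cite{Par}). By \eqref{eq cr}, this length is $\omega_1(J\times[z,\beta z])$, where $J$ is one of the arcs joining $\beta^-$ to $\beta^+$ and $z\notin J$. Thus some fixed box has unbounded mass. By repeated subdivision we find a subsequence, a geodesic $g$, and boxes $B_m$ shrinking to $g$, such that $\omega^{\rho_m}(B_m)\geq1$.

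The stabilizer $\Gamma_g$ is either trivial or generated by a primitive element $\gamma$. Suppose that it is trivial, or that $\ell_{\rho_m}(\gamma)\geq\epsilon>0$ along a further subsequence. Then the sum of $e^{-\ell_{\rho_m}(h)}$ over $h\in\Gamma_g$ is bounded independently of $m$. By Proposition \ref{prop closing}, for a fixed large $T$ there are elements $h_m\notin\Gamma_g$ with $h_mB_m\cap B_m\neq\emptyset$ and $\ell_{\rho_m}(h_m)\leq T$.

No element occurs infinitely often among the $h_m$, since it would fix $g$. By Lemma \ref{lem axes} we may assume that their axes tend to $g$, and we may replace them by their primitive roots. These axes are different from $g$, so the $h_m$ lie in infinitely many conjugacy classes. Choose $m_0$ such that $d(\rho_m,\rho_{m_0})<\delta(T)$ for all large $m$. By Corollary \ref{cor persist}, infinitely many conjugacy classes have $\ell_{\rho_{m_0}}\leq2T$. This is impossible.

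Hence $\Gamma_g=\langle\gamma\rangle$, and $\ell_{\rho_m}(\gamma)\to0$ along the subsequence. The sequence is Cauchy, so Corollary \ref{cor persist} with arbitrarily small $L$ shows that $\ell_{\rho_m}(\gamma)\to0$ along the whole sequence.
\end{proof}

\section{Evaluation along Hitchin rays}

Let $q$ and $\rho_t$ be as in Theorem \ref{thm main}. The flat metric $|q|^{2/n}$ lifts to a CAT(0) metric on $\D$ that is quasi-isometric to the hyperbolic metric. So flat geodesics have endpoints in $\bG$, and these depend continuously on the geodesic. Two flat geodesics that cross transversely at a regular point have distinct, linked endpoints.

In a coordinate with $q=dz^n$, call the direction $e^{i\theta}$ \emph{critical} if the minimum over $j$ of $\cos(\theta+2\pi j/n)$ is attained twice. This means that $e^{in\theta}=(-1)^{n-1}$. So there are $n$ equally spaced critical directions at each regular point, and they are tangent to real trajectories. For a noncritical direction, let $j(\theta)$ be the index attaining the minimum. It takes different values on the two sides of a critical direction.

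The critical unit vectors form an $n$-fold cover of the complement of the zeros in $X$. Its compactification is a finite union $\Sigma$ of translation surfaces, on which the critical direction is horizontal. By Poincar\'e recurrence and Theorem \ref{thm Vor}, almost every point of $\Sigma$ has the following two properties:
\begin{enumerate}[(1)]
\item its horizontal trajectory is nonsingular and recurrent;
\item the nonsingular periodic geodesics through it have a dense set of directions.
\end{enumerate}
Fix a regular point $p\in\D$ such that all $n$ critical vectors at its image in $X$ have both properties.

\begin{prop}\label{prop ray}
Let $g$ be a flat geodesic through $p$ in a critical direction, regarded as a point of $\G$. Then $g\in\E(\rho_{t_m})$ for every sequence $t_m\to\infty$.
\end{prop}

\begin{proof}
We first check that $g$ is irrational. By (1) there are $\gamma_i\neq1$ with $\gamma_ig\to g$. Suppose that $\gamma_i$ fixed the endpoints of $g$. Then $g$ would be parallel to a flat axis of $\gamma_i$. The geodesics parallel to this axis fill a flat strip, possibly of width zero. Since $\gamma_i$ preserves the orientation, it translates this strip, and so preserves the flat geodesic $g$. This would give a closed real trajectory, contrary to the hypothesis. Hence $\gamma_ig\neq g$ in $\G$.

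Let $U$ be a box containing $g$ in its interior. By (2) there are flat geodesics $g_1,g_2$ through $p$ with the following properties. They are lifts of nonsingular periodic geodesics of $\Sigma$. Their directions $\theta_1,\theta_2$ are noncritical and lie on opposite sides of the direction of $g$. They are so close to $g$ that $g_1,g_2\in U$ and $j(\theta_1)\neq j(\theta_2)$.

Fix the coordinate $z$ at $p$ and the corresponding frame from Theorem \ref{thm CL}. Along the closed geodesic below $g_a$, where $a=1,2$, the form $dz$ returns to itself. So the frame returns to itself up to sign. Cut this closed geodesic into finitely many segments to which Theorem \ref{thm CL} applies. On each segment, the parallel transport divided by its largest diagonal factor tends to the coordinate projection $\Pi_{j(\theta_a)}$. Hence the holonomy of the closed geodesic, suitably rescaled, also tends to $\Pi_{j(\theta_a)}$.

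In the fiber at $p$, this holonomy is $\rho_t(h_a)$, up to sign, for an element $h_a$ whose axis is $g_a$ or its reverse. The same alternative holds for both values of $a$. Since $\omega^{\rho_t}$ is invariant under the flip, we may assume that $g_a=(h_a^-,h_a^+)$.

The top eigenline of $\rho_t(h_a)$ is $\xi^1(h_a^+)$, and the complementary invariant hyperplane is $\xi^{n-1}(h_a^-)$. In our frame they tend to the image and the kernel of $\Pi_{j(\theta_a)}$. Represent these lines and hyperplanes by unit vectors and unit covectors. The absolute value of the pairing of $\xi^{n-1}(h_a^-)$ with $\xi^1(h_b^+)$ then tends to $1$ if $a=b$, and to $0$ if $a\neq b$. Let $B\subset U$ be the box with opposite corners $g_1$ and $g_2$. By \eqref{eq cr},
\[
\omega_1^{\rho_t}(B)=\left|\,\log\left|\frac{\Delta_1(h_1^-,h_1^+)\,\Delta_1(h_2^-,h_2^+)}{\Delta_1(h_1^-,h_2^+)\,\Delta_1(h_2^-,h_1^+)}\right|\,\right|\longrightarrow\infty .
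\]
Thus $\omega^{\rho_t}(U)\to\infty$ as $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main} and Corollary \ref{cor Brock}]
Since $n\geq3$, two of the critical directions at $p$ are not parallel. The corresponding geodesics cross. By Proposition \ref{prop ray}, both belong to $\E(\rho_{t_m})$ for every sequence $t_m\to\infty$. Theorem \ref{thm ending}(iii) gives $d(\rho_t,\T)\to\infty$.

The closed nonsingular geodesics of a flat metric fill countably many cylinders. So any nonzero $n$-differential satisfies the hypothesis after multiplication by a suitable $e^{i\theta}$. The function $d(\cdot,\T)$ therefore descends to an unbounded $1$-Lipschitz function on $\Hn/\Mod$, which must have infinite diameter. Having a bounded quotient is preserved by equivariant quasi-isometries, and the pants graph has finitely many orbits of vertices. The corollary follows.
\end{proof}

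\end{document}
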